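\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\unskip\nobreak\hfill\mbox{ $\Box$}\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\gr}{{\rm gr}}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}

\begin{document}

\title{Ordinary fibres over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in a family of varieties with big monodromy the proportion of non-ordinary fibres over the prime field $\Fp$ is $O(p^{-\delta})$ for an explicit $\delta>0$. In particular, as $p\to\infty$, almost all curves of given genus over $\Fp$ are ordinary, and so are almost all hypersurfaces of given degree and dimension.
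\end{abstract}

\parindent=0pt
\parskip=4pt

\section{Introduction}

Consider a smooth projective curve of genus $g$ over $\Fp$ and let $1+a_1T+\cdots+p^gT^{2g}$ be the numerator of its zeta function. The curve is {\it ordinary} if $p$ does not divide $a_g$. For fixed $g$ and large $p$ one expects roughly one curve in $p$ to be non-ordinary. The problem we address is whether this proportion tends to zero at all. It is the counterpart, with a varying curve, of Serre's conjecture that an abelian variety over a number field has many ordinary primes. The opposite regime, with $p$ fixed and $g$ large, is studied in \cite{CEZ,San}.

Two standard tools come to mind. The first is the Hasse invariant, whose zeros are the non-ordinary fibres of a family. In many families it is known not to vanish identically. See Koblitz \cite{Kob} and Illusie \cite{Ill1}, and for recent results Zhu \cite{Zhu1,Zhu2} and Blache \cite{Bla}. However, its degree is proportional to $p$. So the proportion of non-ordinary fibres over $\mathbb F_q$ is $O(p/q)$, which says nothing when $q=p$. The Hasse invariant of a one-parameter family might even be divisible by $x^p-x$.

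The second tool is Deligne's equidistribution theorem \cite{Del}. For $g\le2$ the condition $p\mid a_g$ leaves finitely many values for the bounded quantity $a_g/p^{g/2}$, and the problem is solved. The same observation underlies the proof of Serre's conjecture for abelian surfaces \cite{Saw}. For $g\ge3$ these values become dense and the argument fails. As far as we know, the problem has been open for every $g\ge3$. The purpose of this paper is to solve it, for curves and for families of any dimension and weight.

Let $K$ be a number field and $R_0$ its ring of integers with a non-zero element inverted. Let $S$ be a smooth $R_0$-scheme of finite type with geometrically irreducible fibres of dimension $d\ge1$, and let $f:X\to S$ be smooth and projective. Fix $w$ and put $\cH=R^wf_*\Omega^\bullet_{X/S}$, with Gauss--Manin connection $\nabla$ and Hodge filtration $F$. Our estimates do not change when $S$ is replaced by a dense open subset. So we assume that all Hodge and de Rham sheaves are locally free and that the Hodge spectral sequence degenerates. We write $\Fr$ for the absolute Frobenius and recall the following from \cite[2.3 and Theorem 3.2]{K72}.

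\begin{theorem}[Cartier, Katz]\label{katz}
Modulo a prime $\p$ of $R_0$ the bundle $\cH$ has a filtration $U_0\subset\cdots\subset U_w=\cH$ by horizontal subbundles, and there are horizontal isomorphisms
$$\mathcal C^{-1}:\Fr^*\gr_F^j\cH\longrightarrow U_j/U_{j-1},$$
compatible with base change. The $p$-curvature maps $U_j$ into $U_{j-1}$. On the graded quotients it equals, up to sign, the Frobenius pullback of the Kodaira--Spencer map.
\end{theorem}

From now on $\p$ has residue field $\Fp$, and $S(\Fp)$ denotes the points above $\p$. When $K=\Q$ this covers all primes. A {\it piece} of $\cH$ is the image $H$ of a horizontal idempotent $\pi$ which preserves $F$ and which, modulo each such $\p$, preserves $U$ and commutes with $\mathcal C^{-1}$. Examples are $\cH$ itself, the primitive cohomology of hypersurfaces, and the isotypic parts for a finite group of automorphisms.

We say that $H$ is {\it ordinary at} $s\in S(\Fp)$ if
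$$H_s=U_{i}\oplus F^{i+1}\qquad\mbox{for all }i.$$
For curves this is the notion above. When crystalline cohomology is torsion-free it means that the Newton and Hodge polygons coincide, see \cite[Section 7]{BK}.

Let $n$ be the rank of $H$. In the last two cases below we suppose that $H$ has a perfect horizontal $(-1)^w$-symmetric pairing for which $(F^{i+1})^\perp=F^{w-i}$ and, modulo $\p$, $U_i^\perp=U_{w-1-i}$. The cup product in the middle degree has these properties. We say that $H$ has {\it big monodromy} if the Zariski closure of its monodromy group over $S(\mathbb C)$ contains one of the following groups $G$.
\begin{itemize}
\item[i)] $G={\rm SL}_n$.
\item[ii)] $G={\rm Sp}_n$, where $w$ is odd.
\item[iii)] $G={\rm SO}_n$, where $w$ is even, $n\ne2,4$ and $\gr_F^{w/2}H\ne0$.
\end{itemize}
Throughout we put $\delta=1/(2n^2)$.

\begin{theorem}\label{main}
Suppose that $H$ has big monodromy. Then the number of $s\in S(\Fp)$ at which $H$ is not ordinary is $O(p^{d-\delta})$. The implied constant is independent of $\p$.
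\end{theorem}

The method also controls Frobenius modulo $p$. Let $h$ be the rank of $H/F^1$. At $s\in S(\Fp)$ the composition $H_s/F^1\to U_0\to H_s/F^1$ is the {\it Hasse--Witt map} $W_s$. Write
$$\det(1-TW_s)=1+a_1(s)T+\cdots+a_h(s)T^h\in\Fp[T].$$
For a curve this is the numerator of the zeta function modulo $p$, see \cite{K73}.

\begin{theorem}\label{frobenius}
Suppose that $H$ has big monodromy and that $0<h<n$. Let $\Phi\in\Fp[T_1,\ldots,T_h]$ be non-zero and of degree at most $e$. Then the number of $s\in S(\Fp)$ with $\Phi(a_1(s),\ldots,a_h(s))=0$ is $O(p^{d-\delta})$. The implied constant depends only on the family and on $e$.
\end{theorem}

\begin{corollary}\label{curves}
Fix $g\ge2$. Among the isomorphism classes of curves of genus $g$ over $\Fp$, the non-ordinary ones form a proportion $O(p^{-1/(8g^2)})$. The same holds for the curves whose Jacobian has a rational point of order $p$.
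\end{corollary}

\begin{corollary}\label{hypersurfaces}
Fix $w\ge1$ and $\nu\ge3$. Among the smooth hypersurfaces of degree $\nu$ in $\mathbb P^{w+1}$ over $\Fp$, the non-ordinary ones form a proportion $O(p^{-\delta})$, where $n$ is the primitive Betti number. If $\nu\ge w+2$, the same holds for those whose number of points lies in any prescribed class modulo $p$.
\end{corollary}

Our starting point is the idea of Beukers \cite{Beu} to study a differential system through its polynomial solutions modulo $p$. To each apexpoint of an A-hypergeometric system he attaches a solution of degree less than $p$ in every variable. The number of these solutions decides whether the $p$-curvature vanishes, and vanishing for almost all $p$ gives algebraicity. We use the same two objects on the other side of this alternative. A Hasse invariant is a coordinate of a solution modulo $p$ of degree $O(p)$. We show that {\it non-vanishing} of the $p$-curvature prevents such a coordinate from having many zeros in $\Fp$.

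The zeros are counted by Stepanov's method \cite{Ste}. Its combination with a differential equation is due to Mit'kin \cite{Mit} and Heath-Brown \cite{HB}, who treated the truncated exponential and logarithm. The closest earlier work is that of Ghosh and Ward \cite{GW1,GW2}, who obtain $O(p^{11/12})$ roots for certain truncated hypergeometric series of small order. The difficulty in this method is to prove that the auxiliary function is not zero. Our new ingredient is Proposition \ref{nonzero}, which does this for systems of any rank. It is a Wronskian argument in the spirit of Shidlovskii's lemma, and it uses Katz's observation \cite{K82} that the $p$-curvature lies in the Lie algebra of the differential Galois group.

The exponent $\delta$ is surely far from the truth. Our results also say nothing about the ordinary primes of one given variety.

\section{Some examples}

{\bf Proof} of Corollary \ref{curves}. Let $S$ be the Hilbert scheme of smooth tricanonically embedded curves. It is smooth over $\Z$ with geometrically irreducible fibres \cite{DM}, and the monodromy group on $H^1$ is ${\rm Sp}_{2g}(\Z)$. A curve $Z$ over $\Fp$ occurs $|{\rm PGL}_{5g-5}(\Fp)|/|{\rm Aut}(Z)|$ times in $S(\Fp)$, and $|{\rm Aut}(Z)|$ is bounded in terms of $g$. So the first statement follows from Theorem \ref{main}. The Jacobian has $1+a_1+\cdots+a_g$ points modulo $p$, so the second follows from Theorem \ref{frobenius}.
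\qed

The theorems apply equally to any one-parameter family of curves whose monodromy has finite index in ${\rm Sp}_{2g}(\Z)$, such as Katz's family $y^2=x^\nu-\nu x+t$ treated in \cite{Zhu1}. All but $O(p^{1-\delta})$ of its fibres over $\Fp$ are ordinary.

{\bf Proof} of Corollary \ref{hypersurfaces}. Take the universal family and let $H$ be the primitive cohomology. The remaining cohomology is spanned by powers of the hyperplane class and is ordinary. For cubic surfaces $F$ has a single step and there is nothing to prove. In the other cases the monodromy has finite index in the integral symplectic or orthogonal group and is Zariski dense, by Beauville \cite{Bea}. For even $w$ we have $n\ge6$, and $\gr_F^{w/2}H$ is the middle graded part of the Jacobian ring, which is non-zero. So Theorem \ref{main} applies. If $\nu\ge w+2$ then $0<h<n$, and the number of points is $1-(-1)^wa_1(s)$ modulo $p$ by \cite{K73}. Now apply Theorem \ref{frobenius}.
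\qed

Our next example is a truncated hypergeometric series. Up to normalisation it is one of the apexpoint solutions of \cite{Beu}. For $\nu\ge5$ we know of no earlier bound $o(p)$ for its number of roots.

\begin{theorem}
Fix $\nu\ge3$ and let $\delta=1/(2(\nu-1)^2)$. The polynomial
$$\sum_{0\le j\le(p-1)/\nu}\frac{(\nu j)!}{(j!)^\nu}\,x^j$$
takes each value in $\Fp$ at $O(p^{1-\delta})$ points $x\in\Fp$.
\end{theorem}

{\bf Proof}. Consider the Dwork family $xt_1^\nu+t_2^\nu+\cdots+t_\nu^\nu-t_1\cdots t_\nu=0$. Let $H$ be the part of the primitive cohomology fixed by the diagonal symmetries. The projector is an average with rational coefficients, so $H$ is a piece defined over $\Q$. It has rank $\nu-1$, its Hodge numbers are $1$, and its monodromy is Zariski dense in ${\rm Sp}_{\nu-1}$ for odd $\nu$ and in ${\rm O}_{\nu-1}$ for even $\nu$, see \cite{BH,K09}. The Hasse--Witt map is the coefficient of $(t_1\cdots t_\nu)^{p-1}$ in the $(p-1)$-st power of the equation. Since $(p-1)!/(p-1-\nu j)!\equiv(-1)^{\nu j}(\nu j)!$, this coefficient is our polynomial. Apply Theorem \ref{frobenius} with $\Phi$ linear.
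\qed

Finally we obtain Serre's conjecture on average.

\begin{theorem}
Suppose that $K=\Q$, that $S$ is open in affine $d$-space and that $H$ has big monodromy. Let $2\le B\le T$. The number of primes $p\le B$ at which $t$ has bad or non-ordinary reduction, averaged over $t\in\Z^d\cap[-T,T]^d$, is $O(B^{1-\delta})$.
\end{theorem}

{\bf Proof}. For $p\le T$ each residue class contains $O((T/p)^d)$ points $t$. By Theorem \ref{main} the exceptional classes therefore contain a proportion $O(p^{-\delta})$ of all $t$. Sum over $p\le B$.
\qed

\section{Subconnections of small height}\label{small}

In this section and the next, $R$ is a finitely generated subring of $\mathbb C$, and $C$ is a smooth affine curve over $R$ with geometrically irreducible fibres and coordinate ring $\cO$. To {\it shrink} is to invert a non-zero element of $R$ or of $\cO$. We do this finitely often, and independently of $p$. Thus we may assume that $C=\overline C\setminus D$, with $\overline C$ smooth and projective and $D$ \'etale over $R$, and that $x\in\cO$ is an \'etale coordinate. Put $\partial=d/dx$. We write $L(a)$ for the functions with poles bounded by $aD$, over $R$ or over a field to which $R$ is mapped. Implied constants never depend on this map.

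Let $H$ be a free $\cO$-module of rank $n\ge2$ with a connection $\nabla$. We assume that over $\mathbb C$ it has regular singularities with rational exponents, and that the Zariski closure of its monodromy contains $G={\rm SL}_n$, ${\rm Sp}_n$ or ${\rm SO}_n$. In the last two cases $G$ is defined by a perfect horizontal pairing on $H$, and in the last case $n\ne2,4$.

Let $\g\subset{\rm End}(H)$ be the corresponding Lie algebra. It is a subconnection, which we may assume free with basis $\xi_1,\ldots,\xi_l$. Since the Lie algebra of $G$ is simple, $\g$ is irreducible as a connection over $\mathbb C$.

Let $R\to k$ be a map to a field and let $W$ be a subspace of $\g\otimes k(C)=k(C)^l$. It is the generic fibre of a subbundle $\overline W$ of the trivial bundle on $\overline C_k$. We define its {\it height} by ${\rm ht}(W)=-\deg\overline W$. If $W$ is the kernel of a matrix with entries in $L(a)$, then the quotient by $\overline W$ has rank at most $l$ and embeds in a sum of copies of the line bundle of $aD$. Hence
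\begin{equation}\label{height}
{\rm ht}(W)\le la\deg D.
\end{equation}

\begin{proposition}\label{gap}
After shrinking there is $\beta>0$ with the following property. Let $R\to k$ be a map to a field of characteristic $p$. Then every $\nabla$-stable subspace of $\g\otimes k(C)$ of height less than $\beta p$ is zero or the whole space.
\end{proposition}

{\bf Proof}. Extend $\g$ to a bundle $\overline\g$ on $\overline C$ on which the connection has logarithmic poles, and whose residues have eigenvalues in $q^{-1}\Z\cap[0,1)$ for some fixed $q$. This is Deligne's extension, spread out over $R$.

Let $W$ be a stable subspace of dimension strictly between $0$ and $l$, and let $W'\subset\overline\g_k$ be the subbundle it defines. Then $\deg W'=-{\rm ht}(W)+O(1)$, and $W'$ is stable under the logarithmic connection. Choose a non-zero rational section $\sigma$ of $\det W'$ and apply the residue theorem to the differential $\nabla\sigma/\sigma$. It shows that $\deg W'$ plus the sum of the traces of the residues on $W'$ is zero in $k$. Each trace is a sum of at most $l$ of the eigenvalues above. So $q\deg W'$ is congruent modulo $p$ to an integer of bounded size. Therefore either $|\deg W'|\ge p/q-O(1)$, or $\deg W'$ belongs to a fixed finite set.

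It remains to exclude the second possibility. Subsheaves of $\overline\g$ of given rank and degree are parametrised by a Quot scheme, which is projective over $R$. Stability is the vanishing of the linear map from the subsheaf to the quotient tensored with $\Omega^1(D)$, and so it is a closed condition. The resulting closed subscheme has empty generic fibre, because $\g$ is irreducible over $\mathbb C$. Hence it is empty after shrinking $R$. Only finitely many ranks and degrees occur. We also invert the small primes, and then $\beta=1/(2q)$ will do.
\qed

\section{Zeros of mod $p$ solutions}\label{zeros}

Fix an integer $u\ge1$, with $u<n$ for ${\rm SL}_n$, $u\le n/2$ for ${\rm Sp}_n$ and $u<n/2$ for ${\rm SO}_n$. A {\it frame} in a geometric fibre of $H$ is a $u$-tuple of independent vectors, whose span is isotropic in the last two cases. The group $G$ is transitive on frames. This follows from Witt's theorem, together with the fact that in the orthogonal case every frame is fixed by some reflection.

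Let $E$ be either $H^u$ or $\bigwedge^uH$. A vector of $E$ is called {\it admissible} if it is a frame, respectively the exterior product of a frame. Let $\cY$ be the closure of the admissible vectors in the generic fibre. It is an irreducible cone, of dimension $m$ say, and $1\le m\le n(n-1)$.

Let $y$ denote the coordinates on $E$ given by the basis of $H$. We extend $\partial$ to $\cO[y]$ by the dual connection, so that $\partial(P(Y))=(\partial P)(Y)$ for every horizontal section $Y$. The Lie algebra $\g$ acts on $\cO[y]$ by $\cO$-linear derivations, and $[\partial,\xi]=\nabla_\partial\xi$.

Choose a monic homogeneous Gr\"obner basis for the ideal of $\cY$. After shrinking its coefficients lie in $\cO$, and the quotient $\cA$ of $\cO[y]$ by this basis is free over $\cO$ on the standard monomials. The ideal is stable under $\partial$ and $\g$, since parallel transport and $G$ preserve admissibility. After shrinking again, every geometric fibre of ${\rm Spec}\,\cA$ over $C$ is integral and contains the admissible vectors as a dense subset.

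Given $R\to\Fp$, we keep the names $\cO,\cA,E$ for the reductions. So $\cA$ is a domain. The $p$-curvature of $H$ is $\psi=\nabla_\partial^p$, because $\partial^p$ vanishes on $\cO$. The derivation $\partial^p$ of $\cO[y]$ is the one induced by $\psi$.

\begin{proposition}\label{count}
Let $e\ge1$ and let $R\to\Fp$ be such that $\psi$ is a non-zero element of $\g$. Let $Y\in E$ be horizontal, with coordinates in $L(ep)$, and admissible at the generic point. Let $Q\in\Fp[y]$ have degree at most $e$ and be non-zero in $\cA$. Then the function $Q(Y)$ has $O_e(p^{1-1/(2m+1)})$ zeros in $C(\Fp)$.
\end{proposition}

For the proof we have to keep track of poles. Let $\cA(a,c)$ be the space of combinations of standard monomials of degree at most $c$ with coefficients in $L(a)$. There is a constant $\kappa$ such that $x\in L(\kappa)$ and such that the following holds for any polynomial $P$ of degree at most $c$ with coefficients in $L(a)$.
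\begin{itemize}
\item[(a)] The polynomials $\partial P$ and $\xi_1P,\ldots,\xi_lP$ have degree at most $c$ and coefficients in $L(a+\kappa)$.
\item[(b)] The class of $P$ lies in $\cA(a+\kappa c,c)$.
\end{itemize}
The first statement is clear. For the second, give the variables positive integer weights such that, in each element of the Gr\"obner basis, the leading monomial is heavier than all others. A rewriting step lowers the weight of a monomial and raises the pole order by a bounded amount. Any chain of such steps has length $O(c)$, which proves (b).

The number $N(c)$ of standard monomials of degree at most $c$ is $\alpha c^m+O(c^{m-1})$ with $\alpha>0$. By Riemann--Roch,
\begin{equation}\label{dimension}
\dim_{\Fp}\cA(a,c)=(a\deg D+O(1))\,N(c).
\end{equation}
We introduce a new variable $z$ with $\partial z=0$. It stands for $x^p$, which is constant for $\partial$ and yet agrees with $x$ at all points of $C(\Fp)$.

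\begin{proposition}\label{auxiliary}
There is an integer $B$, independent of $p$ and $Q$, such that for all sufficiently large $c$ there is a non-zero
$$P=\sum_{j=0}^{Bc}z^jP_j,\qquad P_j\in\cA(c^2,c),$$
for which $\sum_jx^j\partial^iP_j\in Q\cA$ whenever $0\le i<c^2$.
\end{proposition}

{\bf Proof}. Suppose that $c\ge B$ and put $a=(1+3\kappa)c^2$. By (a) and (b) the elements $\sum_jx^j\partial^iP_j$ lie in $\cA(a,c)$. Multiplication by $Q$ is injective, and by (b) it maps $\cA(a-\kappa c,c-e)$ into $\cA(a,c)$. By (\ref{dimension}) its image has codimension
$$O(c\cdot c^m+a\cdot c^{m-1})=O(c^{m+1}).$$
We require our $c^2$ elements to lie in this image. That imposes at most $\kappa_1c^{m+3}$ linear conditions over $\Fp$. The number of unknowns is at least $\kappa_2Bc^{m+3}$. Neither $\kappa_1$ nor $\kappa_2>0$ depends on $B$, so it suffices to take $B>\kappa_1/\kappa_2$.
\qed

\begin{proposition}\label{nonzero}
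There is $\eta>0$, independent of $p$, with the following property. Let $\psi$ and $Y$ be as in Proposition \ref{count} and let $1\le c\le\eta p^{1/(2m+1)}$. If $P=\sum_jz^jP_j$ is non-zero and all $P_j\in\cA(c^2,c)$, then
$$\varphi=\sum_jx^{pj}P_j(Y)\ne0.$$
\end{proposition}

{\bf Proof}. Put $k=\Fp(z)$ and consider the $k(C)$-vector space on the standard monomials of degree at most $c$. Let $V$ be the subspace spanned by all $\partial^iP$, and let $r$ be its dimension. Then $1\le r\le N(c)=O(c^m)$, the space $V$ is $\partial$-stable, and the Wronskian
$$\Omega=P\wedge\partial P\wedge\cdots\wedge\partial^{r-1}P$$
is non-zero. By (a) and (b), for $i<r$ the coordinates of $\partial^iP$ and $\xi_j\partial^iP$ are polynomials in $z$ with coefficients in $L(c^2+\kappa r+\kappa c)$. Hence the coordinates of $\Omega$ and of all $\xi_j\partial^iP\wedge\Omega$ lie in $L(a)\otimes\Fp[z]$, where
$$a=(r+1)(c^2+\kappa r+\kappa c)=O(c^{2m+1}).$$
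We take $\eta$ so small that $la\deg D<\min(1,\beta)\,p$ and $2uc<p$.

We first show that $V$ is stable under $\g$. Let $W$ be the space of $\xi\in\g\otimes k(C)$ with $\xi V\subset V$. It is defined by the linear equations $\xi\partial^iP\wedge\Omega=0$ for $i<r$. So ${\rm ht}(W)<\beta p$ by (\ref{height}). It is $\nabla$-stable, because $\nabla_\partial\xi=[\partial,\xi]$ and $\partial V\subset V$. Moreover $V$ is stable under $\partial^p$, so $W$ contains the non-zero element $\psi$. By Proposition \ref{gap}, $W$ is the whole space. Thus
\begin{equation}\label{stable}
\xi_j\partial^iP\wedge\Omega=0\qquad(1\le j\le l,\ 0\le i<r).
\end{equation}

Next we substitute $z=x^p$. This substitution is injective on $L(a)\otimes\Fp[z]$. Indeed, at a pole of $x$ the orders of two non-zero elements of $L(a)$ differ by at most $a\deg D<p$. So the non-zero terms of a sum $\sum g_jx^{pj}$ with $g_j\in L(a)$ have distinct orders there. In particular $\Omega$ stays non-zero. Let $V_0$ be the $\Fp(C)$-span of the elements $(\partial^iP)|_{z=x^p}$ with $i<r$. Then $V_0$ has dimension $r$, and it is $\g$-stable by (\ref{stable}).

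Now extend scalars to an algebraic closure of $\Fp(C)$. There $G$ is generated by root subgroups $\exp(t\xi)$, with $\xi^3=0$ on $H$. On polynomials in $y$ of degree at most $c$ we have $\xi^{2uc+1}=0$. Since $2uc<p$, the root subgroup acts on them by the usual finite sum $\sum_it^i\xi^i/i!$. So $V_0$ is stable under $G$.

Suppose that $\varphi=0$. As $Y$ is horizontal, the value of $(\partial^iP)|_{z=x^p}$ at $Y$ is $\partial^i\varphi=0$. So all of $V_0$ vanishes at $Y$, and therefore on the orbit $GY$. This orbit is dense in the geometric generic fibre of ${\rm Spec}\,\cA$, which is integral. Hence $V_0=0$, contrary to $r\ge1$.
\qed

{\bf Proof} of Proposition \ref{count}. We may assume that $p$ is large. Put $c=\lfloor\eta p^{1/(2m+1)}\rfloor$, so that $c^2<p$. Take $P$ from Proposition \ref{auxiliary}. The corresponding function $\varphi$ is non-zero by Proposition \ref{nonzero}. It lies in $L(\kappa Bcp+c^2+ecp)$, so it has $O(cp)$ zeros, counted with multiplicity.

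Let $s\in C(\Fp)$ be a zero of $Q(Y)$. Since $x(s)^p=x(s)$, we find for $i<c^2$ that
$$(\partial^i\varphi)(s)=\sum_jx(s)^{pj}\,(\partial^iP_j)(Y)(s)
=\Bigl(\sum_jx^j\partial^iP_j\Bigr)(Y)(s)=0.$$
The function $x-x(s)$ is a local parameter at $s$, and $c^2<p$. So $\varphi$ vanishes at $s$ to order at least $c^2$. The number of such $s$ is therefore $O(cp/c^2)=O(p/c)$.
\qed

\section{Proof of the main theorems}\label{proof}

We prove Theorems \ref{main} and \ref{frobenius} together. In either theorem, call the points to be counted {\it bad}. If $F$ has a single step on $H$ there is nothing to prove, so we assume that it has at least two.

We begin by reducing to curves. We may suppose that $S$ is closed in an affine space $\mathbb A^M$. Let $T$ be the affine space over $R_0$ of all affine-linear maps $t:\mathbb A^M\to\mathbb A^{d-1}$, and put
$$I=\{(s,t)\in S\times T\ |\ t(s)=0\}.$$
The projection $I\to S$ is a trivial bundle of affine spaces. So the proportion of bad points in $S(\Fp)$ equals the proportion of pairs in $I(\Fp)$ with $s$ bad.

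By Bertini's theorem the generic fibre of $I\to T$ is a smooth geometrically irreducible curve. By the Lefschetz theorem for quasi-projective varieties \cite[II.1.2]{GM}, the fundamental group of a general fibre maps onto that of $S(\mathbb C)$. Let $R$ be the coordinate ring of $T$, embedded in $\mathbb C$, and regard $I$ as a curve $C$ over $R$. When $d=1$ we simply have $R=R_0$ and $C=S$.

The pullback of $H$ to $C$ has big monodromy. It has regular singularities with rational exponents by \cite{K70}. So after shrinking we are in the setting of Section \ref{small}. Shrinking removes a fixed proper closed subset of $I$, and hence a proportion $O(1/p)$ of its points. It therefore suffices to show that, for every $R\to\Fp$, the curve $C$ has $O(p^{1-\delta})$ bad points over $\Fp$. Since $2m+1\le2n^2$, the bound of Proposition \ref{count} is good enough. We now verify the hypotheses of that proposition.

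By Theorem \ref{katz} the $p$-curvature $\psi$ of $H$ is nilpotent, so it has trace zero. It also annihilates any horizontal pairing. Hence $\psi\in\g$. In characteristic zero the Kodaira--Spencer map of $H$ along $C$ is non-zero, for otherwise $F$ would be horizontal and $H$ reducible. After shrinking it stays non-zero under every $R\to\Fp$. By Theorem \ref{katz} we get $\psi\ne0$.

We take the basis $v_1,\ldots,v_n$ of $H$ to be adapted to $F$. That is, there are integers $j_1\le\cdots\le j_n$ such that the $v_b$ with $j_b\ge j$ form a basis of $F^j$. Modulo $p$, let $\tilde v_b\in U_{j_b}$ be a lift of $\mathcal C^{-1}(\Fr^*v_b)$. Then $\nabla_\partial\tilde v_b\in U_{j_b-1}$. Consequently the sections
$$Y_i=\bigwedge_{j_b\le i}\tilde v_b\qquad\mbox{and}\qquad Y=(\tilde v_1,\ldots,\tilde v_h)$$
are horizontal and do not depend on the lifts. The section $Y_i$ generates $\det U_i$ at every point of $C$, and $Y$ is a basis of $U_0$. We need the following estimate, whose proof is given in Section \ref{poles}.

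\begin{proposition}\label{polebound}
After shrinking there is a constant $e_0$ such that, for every $R\to\Fp$, the coordinates of $Y$ and of all $Y_i$ lie in $L(e_0p)$.
\end{proposition}

For Theorem \ref{main}, fix $i$ and let $u$ be the rank of $U_i$. We may assume that $0<u<n$. We have to count the points where $H\ne U_i\oplus F^{i+1}$.

In cases ii) and iii), taking annihilators shows that the conditions for $i$ and $w-1-i$ are equivalent. So there we may assume that $2i\le w-1$. Then $U_i$ is isotropic. In case iii) we have $u<n/2$, because $\gr_F^{w/2}H\ne0$. Thus in all cases $Y_i$ is an admissible vector of $E=\bigwedge^uH$.

Let $Q$ be the coordinate function on $E$ belonging to $v_1\wedge\cdots\wedge v_u$. The points to be counted are the zeros of $Q(Y_i)$. To see that $Q\ne0$ in $\cA$ we need a frame which spans a complement of $F^{i+1}$. In case i) this is obvious. In the other cases $(F^{i+1})^\perp=F^{w-i}$ is isotropic of dimension $u$, and we take an isotropic subspace dual to it. Proposition \ref{count} now applies. Summation over $i$ proves Theorem \ref{main}.

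For Theorem \ref{frobenius} we take $u=h$ and $E=H^h$. The preceding discussion with $i=0$ shows that $Y$ is admissible. For $y\in E$ let $W(y)$ be the $h\times h$ matrix of the images of its components in $H/F^1$, with respect to $v_1,\ldots,v_h$. At a point $s\in C(\Fp)$ Frobenius acts trivially on the residue field, so $W(Y(s))$ is the matrix of $W_s$.

Let $Q(y)$ be obtained by substituting the non-constant coefficients of $\det(1-TW(y))$ into $\Phi$. It has coefficients in $\Fp$ and degree at most $eh$, and the bad points are the zeros of $Q(Y)$. Over an algebraically closed field, the bases of one isotropic complement of $F^1$ (any complement in case i) are frames for which $W(y)$ runs through all invertible matrices. The coefficients of the characteristic polynomial are algebraically independent, so $Q\ne0$ in $\cA$. Proposition \ref{count} applies again, with a bound which is uniform in $\Phi$.
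\qed

\section{The poles at infinity}\label{poles}

{\bf Proof} of Proposition \ref{polebound}. By semistable reduction \cite{KKMS} there are, after shrinking, a finite cover $\overline C'\to\overline C$ and a projective semistable family $f':X'\to\overline C'$ which agrees with the pullback of $X$ above $C$. They are defined over a finite extension $R'$ of $R$, and every map $R\to\Fp$ extends to a map $R'\to\overline{\mathbb F}_p$. It suffices to bound the poles on $\overline C'$.

Let $\Omega^\bullet$ be the relative logarithmic de Rham complex of $f'$. In characteristic zero all the sheaves $R^if'_*\Omega^\bullet$ and $R^if'_*\Omega^j$ are locally free, by Steenbrink \cite{Stb}. After shrinking $R$ they are locally free over $R'$ as well, and commute with base change. Put $\cH'=R^wf'_*\Omega^\bullet$ and $\mathcal G^j=R^{w-j}f'_*\Omega^j$. These bundles extend $\cH$ and $\gr_F^j\cH$.

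Now pass to $\overline{\mathbb F}_p$. The logarithmic Cartier isomorphism holds for semistable families, see \cite[Theorem 4.12]{Kato} and \cite{Ill2}. It gives the conjugate spectral sequence
$$E_2^{i,j}=\Fr^*R^if'_*\Omega^j\ \Longrightarrow\ R^{i+j}f'_*\Omega^\bullet$$
on the whole of $\overline C'$. Above $C$ it degenerates by \cite[2.3]{K72}. Its terms are locally free, so by induction on the page all differentials vanish everywhere. We obtain subsheaves $U'_j\subset\cH'$ and exact sequences
$$0\to U'_{j-1}\to U'_j\to\Fr^*\mathcal G^j\to0,$$
which extend those of Theorem \ref{katz}.

Let $\tau$ be a local parameter at a point above $D$. There is a constant $\kappa'$, fixed over $R'$ and so independent of $p$, with two properties. First, each $\tau^{\kappa'}v_b$ defines a regular section of $\mathcal G^{j_b}$ at this point. Second, if $v$ is a regular section of $\cH'$, then the coordinates of $\pi v$ with respect to $v_1,\ldots,v_n$ have poles of order at most $\kappa'$.

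By the first property $\tau^{\kappa'p}\Fr^*v_b$ is a regular section of $\Fr^*\mathcal G^{j_b}$. Lift it locally to a regular section $v$ of $U'_{j_b}$. Since $\pi$ preserves $U$ and commutes with $\mathcal C^{-1}$, the section $\tau^{-\kappa'p}\pi v$ is a valid choice for $\tilde v_b$. By the second property its coordinates have poles of order at most $\kappa'(p+1)$.

The sections $Y$ and $Y_i$ do not depend on the lifts, so at each point above $D$ we may compute them with the lifts chosen at that point. Their coordinates therefore have poles of order at most $n\kappa'(p+1)$.
\qed

\end{document}
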